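# Saturation of bosonic Coulomb matter by a repulsive core

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons with charges $\pm1$ in $\mathbb R^3$ and a short-range repulsion of scattering length $a$, hard spheres included. We determine the ground state energy to leading order as $N\to\infty$ and $a\to0$, with no relation imposed between the two limits. In particular, the optimal constant in the stability of the second kind is asymptotic to $c_*a^{-1/3}$ with an explicit $c_*$, whereas Onsager's electrostatic bound gives $a^{-1}$. Dyson's $N^{7/5}$ law crosses over to this linear law at $N\sim a^{-5/6}$, beyond which the local density saturates at an explicit value.

## 1. Introduction and main results

This paper computes the energy of bosonic Coulomb matter whose collapse is prevented by a small repulsive core. To leading order, the answer depends on the core only through its scattering length.

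Cores gave the first proof of the stability of matter. Onsager [20] observed that the Coulomb energy of $N$ hard spheres with diameter $a$ and charges $\pm1$ is at least $-N/a$; see also Fisher and Ruelle [9]. For classical particles this is the right order. For fermions no core is needed, by the theorems of Dyson and Lenard [6] and of Lieb and Thirring [18].

Point bosons are unstable. Using Foldy's analysis of the dense charged gas [10], Dyson [5] showed that their energy is at most $-cN^{7/5}$ and conjectured the sharp constant. Conlon, Lieb and Yau [3] confirmed the exponent. Foldy's and Dyson's formulas were then proved by Lieb and Solovej [16, 17] and Solovej [22].

Bosons therefore need the core, and one may ask how their binding energy diverges as it shrinks. For hard spheres, the results above give the lower bound $-\min\{N/a,\,CN^{7/5}\}$. To our knowledge, neither a better bound nor the correct power of $a$ was known. We show that both terms have the wrong order when $N\gg a^{-5/6}$, and we find the sharp asymptotics in every regime.

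### 1.1. The model

We study the Hamiltonian
$$
H_{N,a}=\sum_{i=1}^N-\frac12\Delta_i+\sum_{i<j}\Big(\frac{e_ie_j}{|x_i-x_j|}+v_a(x_i-x_j)\Big),\qquad v_a=a^{-2}v(\cdot/a),
$$
defined as a quadratic form on $L^2((\mathbb R^3\times\{\pm1\})^N)$. Its ground state energy is denoted by $E(N,a)$. Restricting to bosonic wavefunctions does not change this number, since $\Psi$ can be replaced by the square root of the symmetrisation of $|\Psi|^2$.

At density $\rho$, Foldy's energy per unit volume is $-I_0\rho^{5/4}$, where
$$
I_0=(2/\pi)^{3/4}\int_0^\infty\big(1+y^4-y^2\sqrt{y^4+2}\big)\,dy\approx0.574 .
$$
The energy density of a dilute neutral gas is $2\pi a\rho^2$, by Dyson [4] and Lieb and Yngvason [19]. This suggests comparing $E(N,a)$ with
$$
E^{\rm eff}(N,a)=\inf\Big\{\int_{\mathbb R^3}\tfrac12|\nabla\varphi|^2+2\pi a|\varphi|^4-I_0|\varphi|^{5/2}\ :\ \|\varphi\|_2^2=N\Big\}.
$$
The competition resembles the one in Petrov's droplets [21], with the signs of the mean-field and correlation terms exchanged. The function $2\pi\varrho-I_0\varrho^{1/4}$ has the minimum $-c_*$ at $\varrho_*$, where
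$$
c_*=\tfrac38\pi^{-1/3}I_0^{4/3}\approx0.122,\qquad \varrho_*=(I_0/8\pi)^{4/3}.
$$

### 1.2. Main results

**Assumption 1.1.** The function $v:\mathbb R^3\to[0,\infty]$ is radial and measurable, vanishes for $|x|>R_0$, and is bounded below by a positive constant near the origin. Its scattering length is $1$: the solution of $-\Delta f+vf=0$ that tends to $1$ at infinity equals $1-1/|x|$ for $|x|>R_0$.

**Theorem 1.2.** *Let $v$ satisfy Assumption 1.1.*

*(i) As $N\to\infty$ and $a\to0$ in any manner,*
$$
E(N,a)=(1+o(1))\,E^{\rm eff}(N,a).
$$

*(ii) For small $a$, the limit $e(a)=\lim_N E(N,a)/N=\inf_NE(N,a)/N$ is finite, and*
$$
\lim_{a\to0}a^{1/3}e(a)=-c_* .
$$

Let $\rho_K(z)$ be the number of particles in the cube with centre $z$ and side $Ka^{1/3}$, divided by the volume of that cube.

**Theorem 1.3** (Saturation density). *Let $v$ satisfy Assumption 1.1, let $a\to0$ and $Na^{5/6}\to\infty$, and let $\Psi_N$ be normalised states with energy $(1+o(1))E(N,a)$. Then, for all $\varepsilon>0$,*
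$$
\lim_{K\to\infty}\limsup_{N\to\infty}\frac1N\int_{\mathbb R^3}\Big\langle\rho_K(z)\,\mathbf 1\big(|a^{4/3}\rho_K(z)-\varrho_*|>\varepsilon\big)\Big\rangle_{\Psi_N}dz=0 .
$$

We add a few comments.

1. For $Na^{5/6}\to0$, part (i) gives Dyson's formula. For $Na^{5/6}\to\infty$, it gives $E(N,a)\sim-c_*Na^{-1/3}$. In between, all three terms of the functional contribute. The proof does not give a rate of convergence.
2. The results remain true if the numbers of positive and negative charges are fixed to be $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$. The lower bound holds for all charges, and the trial state of Section 5 covers this choice.
3. Some hypothesis at the origin is necessary. If $v$ vanishes near $0$, a cloud of diameter of order $N^{-1/5}$ does not feel $v_a$ for large $N$, and the $N^{7/5}$ collapse persists.

**Organisation of the paper.** Section 2 states the main estimates and deduces the theorems from them. Section 3 proves the lower bound, using short-distance estimates established in Section 4. Section 5 constructs the trial state. Appendix A treats the decomposition of the Coulomb potential.

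## 2. Notation, strategy and proof of the theorems

### 2.1. Scaling and notation

For $\lambda\ge1$, a dilation maps $H_{N,a}$ to $\lambda^2\mathcal H$, where
$$
\mathcal H=\sum_i-\frac12\Delta_i+\frac1\lambda\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}+\sum_{i<j}v_{a'}(x_i-x_j),\qquad a'=a\lambda .
$$
Set
$$
g=a\lambda^3,\qquad\Omega=N/\lambda,\qquad\kappa=\lambda\Omega^{-2/3},
$$
so that $a'=g\lambda^{-2}$. The substitution $\varphi(x)=\lambda^2\psi(\lambda\Omega^{-1/3}x)$ gives
$$
E^{\rm eff}(N,a)=N\lambda\,\mathfrak e(\kappa,g),\qquad
\mathfrak e(\kappa,g)=\inf_{\substack{\psi\in H^1\\ \|\psi\|_2\le1}}\int\frac\kappa2|\nabla\psi|^2+2\pi g|\psi|^4-I_0|\psi|^{5/2}. \tag{2.1}
$$
The constraint can be relaxed to an inequality because excess mass can be spread out at no cost. We write
$$
\gamma(\varrho)=2\pi\varrho^2-I_0\varrho^{5/4},\qquad\tilde\gamma=\min\{\gamma,0\}.
$$

For a normalised $\Psi$ of finite energy, $\mathbb E$ is the expectation over positions and charges with respect to $|\Psi|^2$. We put
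$$
T=\tfrac12\sum_i\|\nabla_i\Psi\|^2,\qquad V=\mathbb E\sum_{i<j}v_{a'}(x_i-x_j).
$$
The distance from $x_i$ to the nearest other particle is $d_i$. For a set $B$, we write $i\in B$ for $x_i\in B$, and $n_B$ for the number of such $i$. For $K\geq1$, the coarse-grained density is
$$
u(z)=K^{-3}\,n_{z+[-K/2,K/2)^3}.
$$

### 2.2. The main estimates

**Proposition 2.1** (Lower bound). *Let $\lambda=a^{-1/3}$ and $\varepsilon>0$. There is $K_0$ such that, for each $K\ge K_0$ and all $\lambda\ge\lambda_0(\varepsilon,K)$, the following holds. For every $N$ and every normalised $\Psi$ with $\langle\mathcal H\rangle_\Psi\le0$,*
$$
\langle\mathcal H\rangle_\Psi\ge\mathbb E\int\tilde\gamma(u/\lambda)-\varepsilon\Omega
\qquad\text{and}\qquad
\langle\mathcal H\rangle_\Psi\ge(\mathfrak e(\kappa,1)-\varepsilon)\Omega .
$$

**Proposition 2.2** (Upper bound). *Let $N,\lambda\to\infty$ with $\kappa\to\kappa_0\in[0,1]$ and $g\to g_0\in[0,1]$. Then*
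$$
\limsup\frac{E(N,a)}{N\lambda}\le\mathfrak e(\kappa_0,g_0).
$$

When $\lambda=a^{-1/3}$, a unit cube contains about $\lambda$ particles, and the three terms of the functional each contribute an energy of order one. The difficulty in the lower bound is that each of them requires the kinetic energy with its full coefficient.

We use the kinetic energy near collisions for the core. The other two terms come from expanding the square $\sum_i\|(\nabla_i+A_i)\Psi\|^2\ge0$, which gives
$$
T\ge\frac12\,\mathbb E\sum_i\big(\operatorname{div}_iA_i-|A_i|^2\big) \tag{2.2}
$$
for bounded real vector fields $A_i$ that are Lipschitz in $x_i$. We take $A_i$ to be the sum of two almost orthogonal fields. One is built from the charge fluctuations, as in the collective description of plasmas [2], and the other from the density. This replaces the second-quantised analysis and the splitting of momenta in [17].

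### 2.3. Decomposition of the Coulomb potential

Let $U\in C_c^\infty(B(0,1))$ be real and radial, and put $\xi=\nabla U$ and $\chi=\Delta U$. With $\hat\chi(p)=\int\chi(x) e^{-ip\cdot x}dx$, define
$$
\mu_j=\int_0^\infty s^j\hat\chi(s)^2\,ds,\qquad b_\chi=\mu_{-3},
$$
and normalise $U$ by $\mu_1=4\pi$. For the open ball $\beta=B(z,r)$, set
$$
\chi_\beta(x)=\chi\Big(\frac{x-z}r\Big),\qquad\xi_\beta(x)=r\,\xi\Big(\frac{x-z}r\Big),\qquad d\beta=r^{-5}\,dz\,dr .
$$
Then $\operatorname{div}\xi_\beta=\chi_\beta$ and $\int\xi_\beta=0$. We also define
$$
Q_\beta=\sum_ie_i\chi_\beta(x_i),\qquad q_\beta=Q_\beta^2-\sum_i\chi_\beta(x_i)^2 .
$$

Let $m(t)=2/(1+\sqrt{1+4t})$, so that $m+tm^2=1$. The substitutions $r=1/k$ and $k=(2b)^{1/4}y$ give
$$
\int_0^\infty\big(1-m(br^4)\big)\frac{dr}{r^2}=\int_0^\infty\big(1-m(bk^{-4})\big)\,dk=\pi\Big(\frac b{4\pi}\Big)^{1/4}I_0 . \tag{2.3}
$$

The first identity in the next lemma is a decomposition of Fefferman–de la Llave type [8, 12].

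**Lemma 2.3.** *For all configurations and all real coefficients $c_\beta$,*
$$
\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}=\frac12\int q_\beta\,d\beta,\qquad
\Big\|\int c_\beta\,\xi_\beta\,d\beta\Big\|_2^2\le b_\chi\int r^4c_\beta^2\,d\beta . \tag{2.4}
$$
*Moreover, $\chi$ can be chosen so that*
$$
I_\chi:=\frac\pi2\|\chi\|_2^2\,(b_\chi/4\pi)^{1/4}I_0
$$
*is arbitrarily close to $I_0$.*

The small balls are controlled by the kinetic energy and the core.

**Proposition 2.4** (Short distances). *Let $\lambda=a^{-1/3}\ge1$. For all $N$ and all normalised $\Psi$,*
$$
\mathbb E\,\#\{(i,j):i\ne j,\ |x_i-x_j|\le\ell\}\le C\lambda^2\ell^3(T+V)\qquad(\ell\ge\lambda^{-2}), \tag{2.5}
$$
$$
\frac1{2\lambda}\,\mathbb E\int_{r<r_0}q_\beta\,d\beta\ge-C_\chi r_0^{3/2}(T+V)\qquad(\lambda^{-2}\le r_0\le1). \tag{2.6}
$$
*Here $C$ depends only on $v$, and $C_\chi$ only on $v$ and $\chi$.*

### 2.4. Proof of Theorems 1.2 and 1.3

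The function $\mathfrak e$ is finite on $[0,\infty)^2\setminus\{0\}$. This follows from the Gagliardo–Nirenberg inequality if $\kappa>0$, and from a pointwise bound if $g>0$. It is also nondecreasing, concave and upper semicontinuous, being an infimum of nondecreasing affine functions. Hence it is continuous on the two segments where $\max\{\kappa,g\}=1$. On these segments $\mathfrak e\le\mathfrak e(1,1)<0$, as a dilation of $\psi$ shows. Approximating a characteristic function gives $\mathfrak e(0,1)=-c_*$.

For (i), choose $\lambda=\min\{N^{2/5},a^{-1/3}\}$. Then $\lambda\to\infty$ and $\max\{\kappa,g\}=1$. Passing to a subsequence, we may assume $(\kappa,g)\to(\kappa_0,g_0)$. By (2.1), it suffices to show that $E(N,a)/(N\lambda)\to\mathfrak e(\kappa_0,g_0)$. The upper bound is Proposition 2.2.

In the original units, Proposition 2.1 says that
$$
E(N,a)\ge E^{\rm eff}(N,a)-o(1)\,Na^{-1/3}\qquad(a\to0), \tag{2.7}
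$$
uniformly in $N$. Since $a^{-1/3}=\lambda g^{-1/3}$, this is the required lower bound if $g_0>0$. If $g_0=0$, then eventually $\lambda=N^{2/5}$. In that case we drop $v_a\ge0$ and use the theorem of Lieb and Solovej [17], which states that the energy without the core is at least $(\mathfrak e(1,0)-o(1))N^{7/5}$.

For (ii), placing two clusters far apart shows that $E(N,a)$ is subadditive in $N$. The limit therefore exists and equals the infimum. Since $E^{\rm eff}(N,a)\ge-c_*Na^{-1/3}$, the bound (2.7) gives $e(a)\ge-(c_*+o(1))a^{-1/3}$. Part (i) with $N=\lceil1/a\rceil$ gives the reverse inequality.

For Theorem 1.3, take $\lambda=a^{-1/3}$. Then $\kappa\to0$, so $\langle\mathcal H\rangle=(-c_*+o(1))\Omega$. As $\int u=N$, Proposition 2.1 implies
$$
\lim_{K\to\infty}\limsup_{N\to\infty}\frac1\Omega\,\mathbb E\int\Big(\tilde\gamma(u/\lambda)+c_*\frac u\lambda\Big)=0 .
$$
The function $\tilde\gamma(\varrho)+c_*\varrho$ is nonnegative. When $|\varrho-\varrho_*|>\varepsilon$, it is at least $c(\varepsilon)\varrho$ for some $c(\varepsilon)>0$. The claim follows, because $u/\lambda$ is the rescaled version of $a^{4/3}\rho_K$. ∎

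## 3. Analysis of the lower bound

We now prove Proposition 2.1. Throughout this section, $\lambda=a^{-1/3}$ and $\langle\mathcal H\rangle_\Psi\le0$.

We use parameters chosen in the order
$$
\chi,\quad r_0<1<r_1,\quad K>r_1,\quad\eta<1,\quad M>1,\quad\tau<1 .
$$
Constants $C$ depend only on $v$, and constants $C_\chi$ also on $\chi$. Constants $C'$ may depend in addition on $r_0,r_1,K$, and constants $C''$ on all parameters except $\tau$. The symbol $o(\cdot)$ refers to $\lambda\to\infty$ at fixed parameters, uniformly in $N$ and $\Psi$.

### 3.1. A priori bounds

Divide space into a grid of cubes $B$ of side $K$. All estimates will be uniform in the position of the grid. Let $\mathcal B_B$ be the set of balls contained in $B$ with $r_0<r<r_1$, and put
$$
\varrho_B=\frac{n_B}{\lambda K^3},\qquad Z_B=\frac1\lambda\int_{\mathcal B_B}Q_\beta^2\,d\beta .
$$
We drop $Q_\beta^2\ge0$ for all other balls with $r>r_0$. Then (2.4) and (2.6) give
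$$
\langle\mathcal H\rangle_\Psi\ge(1-C_\chi r_0^{3/2})(T+V)+\mathbb E\sum_B\Big(\frac{Z_B}2-\frac{\|\chi\|_2^2\,n_B}{2\lambda r_0}\Big). \tag{3.1}
$$
Applying this with one fixed $\chi$ and one fixed small $r_0$ shows that $T+V\le C\Omega$. Together with (2.5), and (3.1) for general parameters, we obtain
$$
T+V\le C\Omega,\qquad\sum_BK^3\varrho_B=\Omega,\qquad\mathbb E\sum_BK^3\varrho_B^2\le C\Omega,\qquad\mathbb E\sum_BZ_B\le C'\Omega . \tag{3.2}
$$

### 3.2. Local uniformity and the energy of the core

Define the discrepancy of an occupied cube by
$$
D_B=\sup_f\frac1{n_B}\Big(\Big|\sum_{i\in B}f(x_i)\Big|+\Big|\sum_{i\in B}e_if(x_i)\Big|\Big)\le2 .
$$
The supremum is over real functions with $\int_Bf=0$ and $\|f\|_{C^1(B)}\le1$. For empty cubes we set $D_B=0$.

Let $R=\lambda^{-1/2}$. Let $n_B^{\rm c}$ count the particles of $B$ that are at distance more than $R$ from $\partial B$ and satisfy $R_0a'<d_i<R$. Both $D_B$ and $n_B^{\rm c}$ depend only on the particles in $B$.

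We call $B$ *sparse* if $\varrho_B<\tau$. We call it *regular* if
$$
\tau\le\varrho_B\le\tau^{-1},\qquad D_B\le\tau,\qquad n_B^{\rm c}\ge(1-\tau)\frac{4\pi R^3n_B^2}{3K^3}. \tag{3.3}
$$
All other cubes are *exceptional*. Finally, we split $T=T_{\rm in}+T_{\rm out}$, where
$$
T_{\rm in}=\frac12\sum_i\int\mathbf 1(d_i<R)\,|\nabla_i\Psi|^2 .
$$

**Lemma 3.1.** *We have*
$$
\mathbb E\sum_{B\text{ exceptional}}K^3\varrho_B\le C\tau\Omega+o(\Omega), \tag{3.4}
$$
$$
T_{\rm in}+V\ge(1-\tau)\,\mathbb E\sum_{B\text{ regular}}2\pi K^3\varrho_B^2 . \tag{3.5}
$$

*Proof.* By (3.2), the cubes with $\varrho_B>1/\tau$ contribute at most $C\tau\Omega$ to (3.4). For the others we use an entropy argument, as in the theory of hydrodynamic limits [11].

First consider $n$ independent uniform points in $B$ with arbitrary fixed charges, where $\tau\le n/(\lambda K^3)\le1/\tau$. Chebyshev's inequality, applied to a finite net of test functions in the supremum norm, shows that $D_B\to0$ in probability.

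The number of ordered pairs at distance less than $R$ has mean $(1+o(1))4\pi R^3n^2/(3K^3)$, which is of order $\lambda^{1/2}$. Its variance is $O(n^2R^3+n^3R^6)=O(\lambda^{1/2})$. Among these pairs, only $O(1)$ on average are within $2R$ of $\partial B$, or closer than $R_0a'$, or within $2R$ of a third point. Hence (3.3) fails with probability at most $p_\lambda$, where $p_\lambda\to0$ uniformly in $n$ and in the charges.

Now condition $|\Psi|^2$ on the charges, on the labels of the particles in $B$, and on the positions of the other particles. The uniform measure on $B^n$ satisfies the logarithmic Sobolev inequality
$$
\operatorname{Ent}(|\psi|^2)\le CK^2\int|\nabla\psi|^2,
$$
with $C$ independent of $n$ [1, Chapter 5]. An event of uniform measure at most $p$ has probability at most $(\log2+\operatorname{Ent})/\log(1/p)$ under a law with relative entropy $\operatorname{Ent}$ [13, Appendix 1].

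At most $\Omega/\tau$ cubes are not sparse. The expected number of exceptional cubes with $\varrho_B\le1/\tau$ is therefore at most
$$
\frac{\Omega/\tau+CK^2T}{\log(1/p_\lambda)}=o(\Omega).
$$
This proves (3.4).

Dyson's lemma [4], in the form [15, Lemma 2.5], implies that for every set $S$ that is star-shaped about $0$,
$$
\int_S|\nabla\psi|^2+v_{a'}|\psi|^2\ge\frac{3a'}{R^3}\int_S\mathbf 1(R_0a'<|x|<R)\,|\psi|^2 .
$$
Apply this in the variable $x_i$, on the Voronoi cell of each other particle intersected with the ball of radius $R$ about that particle. Since $\sum_{i<j}v_{a'}(x_i-x_j)\ge\frac12\sum_iv_{a'}(d_i)$, we get
$$
T_{\rm in}+V\ge\frac{3a'}{2R^3}\,\mathbb E\sum_Bn_B^{\rm c}.
$$
Inserting (3.3) and $a'=\lambda^{-2}$ gives (3.5). ∎

### 3.3. Charge fluctuations and Foldy's energy

Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a cube $B$ and $\beta\in\mathcal B_B$, put
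$$
\theta_B=\theta(Z_B/M),\qquad t_\beta=b_\chi\varrho_Br^4,\qquad m_\beta=m(t_\beta).
$$
Define
$$
\Phi_B(x)=\theta_B\int_{\mathcal B_B}m_\beta Q_\beta\,\xi_\beta(x)\,d\beta,\qquad F_i=-\frac{e_i}\lambda\Phi_B(x_i)\quad(i\in B).
$$
The field $\Phi_B$ vanishes on $\partial B$, and $\varrho_B$ is constant while $x_i$ moves inside $B$. Thus $F_i$ is Lipschitz in $x_i$. By the Cauchy–Schwarz inequality,
$$
\|\Phi_B\|_{C^1}\le C'\theta_B(\lambda Z_B)^{1/2},\qquad|F_i|\le C''\lambda^{-1/2}. \tag{3.6}
$$
Let $n_B^\partial$ count the particles of $B$ within distance $2r_1$ of $\partial B$.

**Lemma 3.2.** *For almost every configuration,*
$$
\frac12\sum_{i\in B}\big(\operatorname{div}_iF_i-|F_i|^2\big)+\frac{Z_B}2-\frac{\|\chi\|_2^2\,n_B}{2\lambda r_0}\ge-I_\chi K^3\varrho_B^{5/4}-\mathcal E_B,
$$
*where*
$$
\mathcal E_B=\frac{C_\chi}\lambda\Big(\frac{n_B}{r_1}+\frac{n_B^\partial}{r_0}\Big)+C'\varrho_B\mathbf 1(Z_B\ge M)+C'\varrho_BD_B\theta_B^2Z_B .
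$$

*Proof.* All integrals over balls in this proof are over $\mathcal B_B$. The derivative in $\operatorname{div}_iF_i$ falls on $\xi_\beta(x_i)$, on $Q_\beta$ or on $\theta_B$. This gives
$$
\sum_{i\in B}\operatorname{div}_iF_i=-\frac{\theta_B}\lambda\int m_\beta Q_\beta^2\,d\beta-\frac{\theta_B}\lambda\sum_{i\in B}\int m_\beta(\xi_\beta\cdot\nabla\chi_\beta)(x_i)\,d\beta+\mathcal R . \tag{3.7}
$$
Since $|\nabla_i\theta_B|\le C'M^{-1}(Z_B/\lambda)^{1/2}\,\mathbf 1(M\le Z_B\le2M)$, the remainder satisfies
$$
|\mathcal R|\le C'\varrho_B\mathbf 1(Z_B\ge M).
$$

Apply the definition of $D_B$ to $|\Phi_B|^2$ minus its mean. Then (3.6) and the second part of (2.4) give
$$
\sum_{i\in B}|F_i|^2\le\frac{\theta_B^2}\lambda\int t_\beta m_\beta^2Q_\beta^2\,d\beta+C'\varrho_BD_B\theta_B^2Z_B .
$$
The terms containing $Q_\beta^2$, including $Z_B/2$, therefore add up to
$$
\frac1{2\lambda}\int\big(1-\theta_Bm_\beta-\theta_B^2t_\beta m_\beta^2\big)Q_\beta^2\,d\beta .
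$$
This is nonnegative, because $m+tm^2=1$ and $0\le\theta_B\le1$.

In the second term of (3.7), we may replace $\theta_B$ by $1$ at the cost $C'\varrho_B\mathbf 1(Z_B\ge M)$. If $x_i$ is farther than $2r_1$ from $\partial B$, the integral over $z$ is unrestricted. Since $\int\xi\cdot\nabla\chi=-\|\chi\|_2^2$, we then have
$$
-\int m_\beta(\xi_\beta\cdot\nabla\chi_\beta)(x_i)\,d\beta=\|\chi\|_2^2\int_{r_0}^{r_1}m(b_\chi\varrho_Br^4)\frac{dr}{r^2}.
$$
For the other particles, both sides of this identity are bounded by $C_\chi/r_0$.

Up to errors included in $\mathcal E_B$, we are left with
$$
-\frac{\|\chi\|_2^2\,n_B}{2\lambda}\int_{r_0}^{r_1}\big(1-m(b_\chi\varrho_Br^4)\big)\frac{dr}{r^2}\ge-I_\chi K^3\varrho_B^{5/4},
$$
where we used (2.3). ∎

### 3.4. The gradient term

**Lemma 3.3.** *Let $h>0$, and let $\sigma>0$ be smooth and even, with*
$$
\int\sigma=1,\qquad\sigma\le Ch^{-3},\qquad|\nabla\sigma|\le\sigma/h,\qquad|\nabla^2\sigma|\le C\sigma/h^2 .
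$$
*For $\nu>0$, put*
$$
\rho=\sum_i\sigma(\cdot-x_i),\qquad Y=-\frac{\nabla\rho}{2(\rho+\nu)},\qquad G=\sigma*Y,\qquad G_i=G(x_i).
$$
*Then $|G|\le h^{-1}$, $|\nabla G|\le h^{-2}$, and*
$$
\sum_i\big(\operatorname{div}_iG_i-|G_i|^2\big)\ge\int\big|\nabla\sqrt{\rho+\nu}\big|^2-\frac{CN}{\nu h^5}.
$$

*Proof.* The bounds on $G$ follow from $|Y|\le1/(2h)$. Jensen's inequality gives $\sum_i|G_i|^2\le\int(\rho+\nu)|Y|^2$, and
$$
\sum_i(\operatorname{div}G)(x_i)=-\int\nabla\rho\cdot Y .
$$
The difference of the last two integrals is $\int|\nabla\sqrt{\rho+\nu}|^2$.

It remains to account for the dependence of $Y$ on $x_i$. We have $|\nabla_{x_i}Y(z)|\le C\sigma(z-x_i)/(\nu h^2)$. This changes $\operatorname{div}_iG_i$ by at most $C/(\nu h^5)$. ∎

Let $\zeta$ be the probability density proportional to $e^{-\sqrt{1+|x|^2}}$, and let $\zeta_h=h^{-3}\zeta(\cdot/h)$. Define
$$
h=\eta\sqrt\lambda,\qquad w=\zeta*u,\qquad w_h=\zeta_h*w,\qquad\varphi=\sqrt{w_h+1}-1 .
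$$
Lemma 3.3 applies to $\rho=w_h$ at scale $h$, and to $\rho=w$ at scale $1$, with constants independent of $K$.

From now on, $G$ is the field associated with $\rho=w_h$ and $\nu=1$. It does not depend on the grid, and it satisfies
$$
\sum_i\big(\operatorname{div}_iG_i-|G_i|^2\big)\ge\int|\nabla\varphi|^2-o(\Omega). \tag{3.8}
$$

**Lemma 3.4.** *We have*
$$
\mathbb E\int\big|\tilde\gamma(u/\lambda)-\tilde\gamma(\varphi^2/\lambda)\big|\le C\big(K^{-1}+\eta^{1/2}+\lambda^{-1/4}\big)\Omega .
$$

*Proof.* Let $\Theta$ be the positive zero of $\gamma$, so that $\tilde\gamma(s)=\gamma(\min\{s,\Theta\})$. Then
$$
|\tilde\gamma(s)-\tilde\gamma(t)|\le C\min\{1,(s+t)^{1/4}\}\,|s-t|, \tag{3.9}
$$
$$
|\tilde\gamma(s)-\tilde\gamma(t)|\le C(s+t)^{3/4}\big|\sqrt{1+s}-\sqrt{1+t}\big|^{1/2}. \tag{3.10}
$$
For (3.10), it suffices to consider $s,t\le\Theta$, and there it follows from (3.9).

We have $\|u-w\|_1\le CN/K$. By (3.9), replacing $u$ by $w$ costs at most $C\Omega/K$.

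Next let $S=\sqrt{1+w/\lambda}$ and $S_h=\sqrt{1+w_h/\lambda}=\sqrt{\zeta_h*S^2}$. We apply Lemma 3.3 with $\rho=w$ and $\nu=\lambda$. Together with (2.2) and (3.2), it gives $\mathbb E\|\nabla S\|_2^2\le C\Omega/\lambda$. The triangle inequality in $L^2(\zeta_h\,dy)$ then yields
$$
\mathbb E\|S_h-S\|_2^2\le\mathbb E\int\zeta_h(y)\,\|S(\cdot-y)-S\|_2^2\,dy\le Ch^2\,\mathbb E\|\nabla S\|_2^2\le C\eta^2\Omega .
$$
By (3.10) and Hölder's inequality, replacing $w$ by $w_h$ costs at most $C\eta^{1/2}\Omega$.

Finally, $0\le w_h-\varphi^2=2\varphi\le2w_h^{3/4}$. By (3.9), replacing $w_h$ by $\varphi^2$ costs at most $C\lambda^{-1/4}\Omega$. ∎

### 3.5. Conclusion of the proof of Proposition 2.1

Let $A_i=F_i+G_i$. Expanding $|(\nabla_i+A_i)\Psi|^2\ge0$ on the set $\{d_i\ge R\}$ only, we find
$$
T_{\rm out}\ge\frac12\,\mathbb E\sum_i\big(\operatorname{div}_iA_i-|A_i|^2\big)-\sqrt{2T}\,\Big(\mathbb E\sum_i\mathbf 1(d_i<R)|A_i|^2\Big)^{1/2}. \tag{3.11}
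$$
Here $|A_i|^2\le C''/\lambda$. By (2.5) and (3.2), the expected number of particles with $d_i<R$ is at most $C\lambda^{1/2}\Omega$. The last term of (3.11) is therefore $o(\Omega)$.

To bound the cross term $F_i\cdot G_i$, we replace $G(x_i)$ by the value of $G$ at the centre of $B$. Since $\int_B\Phi_B=0$, the definition of $D_B$ and (3.6) give
$$
\Big|\sum_{i\in B}F_i\cdot G_i\Big|\le C'\varrho_B\Big(\frac{D_B}h+\frac1{h^2}\Big)\theta_B(\lambda Z_B)^{1/2}\le C''\varrho_B\big(D_B+\lambda^{-1/2}\big)\min\{1,Z_B^{1/2}\}. \tag{3.12}
$$
The last term of $\mathcal E_B$ obeys the same bound.

We now sum the errors. By (3.2), (3.4) and the Cauchy–Schwarz inequality,
$$
\mathbb E\sum_B\varrho_BD_B\min\{1,Z_B^{1/2}\}\le C'\tau^{1/2}\Omega+o(\Omega).
$$
Here we used $\varrho_B\le(\tau\varrho_B)^{1/2}$ on sparse cubes and $D_B\le\tau$ on regular ones. Likewise,
$$
\mathbb E\sum_B\varrho_B\mathbf 1(Z_B\ge M)\le C'M^{-1/2}\Omega .
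$$
Hölder's inequality, (3.2) and (3.4) also give
$$
\mathbb E\sum_BK^3\varrho_B^{5/4}\le C\Omega,\qquad\mathbb E\sum_{B\text{ not regular}}K^3\varrho_B^{5/4}\le C\tau^{1/4}\Omega+o(\Omega).
$$
Using $\gamma\ge\tilde\gamma$ on regular cubes and $\tilde\gamma\le0$ on the others, we deduce from (3.5) that
$$
T_{\rm in}+V-I_\chi\,\mathbb E\sum_BK^3\varrho_B^{5/4}\ge\mathbb E\sum_BK^3\tilde\gamma(\varrho_B)-C\big(|I_\chi-I_0|+\tau^{1/4}\big)\Omega-o(\Omega). \tag{3.13}
$$

Insert (3.11) into (3.1), and apply Lemma 3.2, (3.8), (3.12) and (3.13). Then average over translations of the grid. The average of $\sum_BK^3\tilde\gamma(\varrho_B)$ is $\int\tilde\gamma(u/\lambda)$, and the average of $\sum_Bn_B^\partial$ is at most $CNr_1/K$. We arrive at
$$
\langle\mathcal H\rangle_\Psi\ge\mathbb E\int\Big(\frac12|\nabla\varphi|^2+\tilde\gamma(u/\lambda)\Big)-\delta\Omega, \tag{3.14}
$$
where
$$
\delta=C|I_\chi-I_0|+C_\chi\Big(r_0^{3/2}+\frac1{r_1}+\frac{r_1}{r_0K}\Big)+C'M^{-1/2}+C''\tau^{1/4}+o(1).
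$$
Choosing the parameters in the stated order makes $\delta$ as small as we like. Dropping the gradient in (3.14) gives the first inequality of Proposition 2.1.

For the second, we use Lemma 3.4 to replace $u$ by $\varphi^2$ in (3.14). Define $\psi$ by
$$
\sqrt\lambda\,\psi(\Omega^{-1/3}x)=\min\{\varphi(x),\sqrt{\lambda\Theta}\}.
$$
Since $\int\varphi^2\le N$, we have $\|\psi\|_2\le1$. Hence, for every configuration,
$$
\int\frac12|\nabla\varphi|^2+\tilde\gamma(\varphi^2/\lambda)\ge\Omega\int\frac\kappa2|\nabla\psi|^2+\gamma(\psi^2)\ge\Omega\,\mathfrak e(\kappa,1).
$$
This completes the proof. ∎

## 4. Estimates at short distances

This section proves Proposition 2.4. We bound an attraction by kinetic energy and repulsion, using the Poincaré–Sobolev inequality in lightly occupied boxes and convexity in crowded ones. This technique is used by Triay and Visconti [23, Section 4] for a three-body repulsion. The division into cells goes back to [19].

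For a cube $\Lambda$, define the local energy
$$
\mathfrak h_\Lambda=\frac12\sum_i\int\mathbf 1_\Lambda(x_i)|\nabla_i\Psi|^2+\mathbb E\sum_{i<j}\mathbf 1_\Lambda(x_i)\mathbf 1_\Lambda(x_j)\,v_{a'}(x_i-x_j).
$$
The concentric cube with three times the side is denoted by $\Lambda^*$. For any grid of cubes,
$$
\sum_\Lambda\mathfrak h_{\Lambda^*}\le27(T+V). \tag{4.1}
$$
If $\bar\psi$ is the mean of $\psi$ on $\Lambda$, the Poincaré–Sobolev inequality reads
$$
\|\psi-\bar\psi\|_{L^6(\Lambda)}\le C\|\nabla\psi\|_{L^2(\Lambda)}. \tag{4.2}
$$

### 4.1. Counting pairs

**Lemma 4.1.** *If $\Lambda$ has side $\ell\ge a'$, then*
$$
\mathbb E\,n_\Lambda(n_\Lambda-1)\le C(\ell^3/a')\,\mathfrak h_\Lambda .
$$

*Proof.* By scaling, we may take $a'=1$. We condition on the particles outside $\Lambda$. It then suffices to show that $n\ge2$ particles in $\Lambda$ have Neumann energy at least $cn^2/\ell^3$. Fix $s_0\le1$ such that $v\ge c>0$ on $\{|x|\le\sqrt3s_0\}$.

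Consider first two particles in a cube of side $s\ge s_0$. Fix the position $y$ of one of them, and let $\Lambda_0$ be a subcube of side $s_0$ containing $y$. By (4.2),
$$
|\bar\psi|^2\le C\int_{\Lambda_0}\big(|\psi|^2+|\psi-\bar\psi|^2\big)\le C\int\big(v(x-y)|\psi|^2+|\nabla\psi|^2\big)\,dx .
$$
Also $\|\psi\|_2^2\le s^3|\bar\psi|^2+Cs^2\|\nabla\psi\|_2^2$. The two-particle energy is therefore at least $c/s^3$.

For general $n$, let $k=\lfloor(n/2)^{1/3}\rfloor$, so that $n/16\le k^3\le n/2$.

If $\ell/k\ge s_0$, divide $\Lambda$ into $k^3$ equal cells. Every assignment of the particles to cells contains at least $(n-k^3)/2\ge n/4$ disjoint pairs that share a cell. The two-particle bound gives an energy of at least $cnk^3/\ell^3\ge c'n^2/\ell^3$.

If $\ell/k<s_0$, use instead $k'^3$ cells, where $k'=\lceil\ell/s_0\rceil\le k$. Within each cell, $v\ge c$. By convexity, the number of ordered pairs that share a cell is at least
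$$
n^2/k'^3-n\ge n^2/(2k'^3)\ge cn^2/\ell^3 .
$$
The potential energy alone then gives the claim. ∎

To obtain (2.5), take a grid of side $\ell$, apply Lemma 4.1 to the cubes $\Lambda^*$, and use (4.1).

### 4.2. The Coulomb energy of small balls

Let $\Lambda$ have side $r_0$. In this subsection, integrals over balls are restricted to $z\in\Lambda$ and $r<r_0$, so that all balls lie in $\Lambda^*$. Constants may depend on $\chi$.

Condition on the particles outside $\Lambda^*$. Let $n$ be the number of particles inside, and let $t$ be their kinetic energy in the normalised conditional state. We claim that, for $0<\delta\le1$,
$$
\frac1{2\lambda}\,\mathbb E\int q_\beta\,d\beta\ge-\Big(\delta+\frac{Cr_0}\lambda\Big)t-\frac{C\,n(n-1)}{\delta\lambda^2}. \tag{4.3}
$$

Assume this for the moment, and take $\delta=r_0^{3/2}$. Since $r_0\ge\lambda^{-2}$, we have $r_0/\lambda\le\delta$. By Lemma 4.1, the average of the right side of (4.3) is at least $-Cr_0^{3/2}\mathfrak h_{\Lambda^*}$. Summing over a grid and using (4.1) proves (2.6).

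*Proof of (4.3).* We may assume $n\ge2$, since otherwise $q_\beta=0$. We have $\int|\chi_\beta(x)\chi_\beta(y)|\,d\beta\le C/|x-y|$. By Hardy's inequality and dominated convergence, we may therefore discard the balls below some positive radius, provided that our estimates are uniform in that radius.

With a large constant $C_1$, set
$$
s=\min\Big\{r_0,\frac{\delta\lambda}{C_1n}\Big\}.
$$
For the balls with $r>s$, we use $q_\beta\ge-\sum_i\chi_\beta(x_i)^2$. Such balls exist only if $s<r_0$, and they contribute at least
$$
-\frac{Cn}{\lambda s}=-\frac{CC_1n^2}{\delta\lambda^2}.
$$

From now on we consider only $r<s$. Define
$$
y_\beta=\frac{C_1(rs)^{1/2}n_\beta}{\delta\lambda}\le1,\qquad Q_\beta^{(i)}=Q_\beta-e_i\chi_\beta(x_i),
$$
$$
A_i=-\frac{e_i}\lambda\int(1-y_\beta)\,Q_\beta^{(i)}\xi_\beta(x_i)\,d\beta .
$$
The count $n_\beta$ does not depend on $x_i$ while $x_i\in\beta$, and $\xi_\beta$ is supported in $\beta$. Hence $A_i$ is smooth in $x_i$ and vanishes on $\partial\Lambda^*$. Moreover,
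$$
\sum_i\operatorname{div}_iA_i=-\frac1\lambda\int(1-y_\beta)\,q_\beta\,d\beta .
$$

We have $|\xi_\beta|\le Cr\mathbf 1_\beta$ and $\int r(r/s)^{1/2}\mathbf 1_\beta(x)\,d\beta\le C$. The Cauchy–Schwarz inequality thus gives
$$
|A_i|^2\le\frac C{\lambda^2}\int(rs)^{1/2}\,|Q_\beta^{(i)}|^2\,\mathbf 1_\beta(x_i)\,d\beta .
$$
For $x_i\in\beta$, we have $|Q_\beta^{(i)}|^2\le C(Q_\beta^2+1)\mathbf 1(n_\beta\ge2)$. So, for $C_1$ large enough,
$$
\sum_i|A_i|^2\le\frac\delta\lambda\int y_\beta(Q_\beta^2+1)\,\mathbf 1(n_\beta\ge2)\,d\beta .
$$

Now apply (2.2) in $\Lambda^*$ to the fields $A_i/\delta$. The terms containing $Q_\beta^2$ cancel, and we obtain
$$
\begin{aligned}
\delta t+\frac1{2\lambda}\,\mathbb E\int q_\beta\,d\beta
&\ge\frac1{2\lambda}\,\mathbb E\int y_\beta\,(q_\beta-Q_\beta^2-1)\,\mathbf 1(n_\beta\ge2)\,d\beta\\
&\ge-\frac C{\delta\lambda^2}\,\mathbb E\int(rs)^{1/2}n_\beta(n_\beta-1)\,d\beta\\
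&\ge-\frac C{\delta\lambda^2}\,\mathbb E\sum_{i\ne j}W(x_i-x_j),
\end{aligned}
$$
where $W(x)=(s/|x|)^{1/2}\mathbf 1(|x|<2s)$.

This pair potential satisfies $\|W\|_1\le Cr_0^3$ and $\|W\|_{3/2}\le Cs^2$. Applying (4.2) and Hölder's inequality in the variable $x_i$, we get
$$
\mathbb E\sum_{i\ne j}W(x_i-x_j)\le Cn(n-1)+Cns^2t .
$$
Since $ns^2\le\delta\lambda r_0/C_1$, this proves (4.3), and with it Proposition 2.4. ∎

## 5. Construction of the trial state

We prove Proposition 2.2. Fix $0\le\psi\in C_c^\infty(\mathbb R^3)$ with $\|\psi\|_2<1$, and fix $K\ge1$. Constants may depend on $\psi$ and $K$. Put
$$
\varphi(x)=\sqrt\lambda\,\psi(\Omega^{-1/3}x).
$$
As $\kappa$ is bounded, we have $\Omega\to\infty$ and $|\nabla\varphi|\le C$.

Let $P$ be the law of the Poisson process on $\mathbb R^3\times\{\pm1\}$ with intensity $\frac12\varphi^2dx$ for each sign. Given a symmetric function $\Xi\ge0$ of the configuration, consider the Fock vector with $n$-particle components proportional to
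$$
(2^nn!)^{-1/2}\;\Xi\,\prod_{i=1}^n\varphi(x_i).
$$
Its particle distribution is proportional to $\Xi^2P$. We shall take $\Xi=J\prod_B\Gamma_B^{1/2}$, where $\Gamma_B$ describes screening and $J$ describes the cores.

We use the Mecke formula [14, Chapter 4]. It states that the expectation of a sum over distinct points of a Poisson process is obtained by integrating these points against the intensity and adding them to the configuration.

### 5.1. Screening

Consider the cubes $B$ of a grid of side $K$ that lie within distance $1$ of $\operatorname{supp}\varphi$. There are at most $C\Omega$ of them. Let $\varrho_B$ now denote the value of $\varphi^2/\lambda$ at the centre of $B$. Then $\varphi^2/\lambda=\varrho_B+o(1)$ on $B^*$. All error terms below are uniform in $B$.

For $k\in(\pi/K)\{1,2,\dots\}^3$ with $|k|\le K$, let $s_k$ be the real normalised Dirichlet eigenfunction of $B$ with wave vector $k$, extended by zero. Define
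$$
X_k=\lambda^{-1/2}\sum_ie_is_k(x_i),\qquad\alpha_k=\frac{4\pi}{|k|^4}\,m\Big(\frac{4\pi\varrho_B}{|k|^4}\Big),\qquad\Gamma_B=\exp\Big(-\sum_k\alpha_kX_k^2\Big).
$$
Let $P'$ be the probability measure proportional to $\prod_B\Gamma_B\,P$, with expectation $\mathbb E'$. Different cubes are independent under $P'$. For $i\in B$, set
$$
A_i=\frac{\nabla\varphi}\varphi(x_i)+\frac12\nabla_i\log\Gamma_B,\qquad\mathcal C_B=\frac1\lambda\sum_{\substack{i<j\\ i,j\in B}}\frac{e_ie_j}{|x_i-x_j|}.
$$

**Lemma 5.1.** *We have*
$$
\mathbb E'\Big[\frac12\sum_{i\in B}|A_i|^2+\mathcal C_B\Big]\le\frac12\int_B|\nabla\varphi|^2-K^3I_K(\varrho_B)+o(1),
$$
*where*
$$
I_K(\varrho)=\frac1{K^3}\sum_k\frac{2\pi\varrho}{|k|^2}\Big(1-m\Big(\frac{4\pi\varrho}{|k|^4}\Big)\Big).
$$

*Proof.* Write $\varrho=\varrho_B$. For uniformity in $B$, it suffices to argue along sequences for which $\varrho$ converges.

Under $P$, the $X_k$ have bounded moments. They converge to independent centred Gaussians of variance $\varrho$. In particular $\mathbb E_P\Gamma_B\ge c>0$, so that $P'\le CP$ on any bounded number of cubes. Under $P'$, the limiting variances are $\varrho/(1+2\varrho\alpha_k)$.

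Adding one point changes $\Gamma_B$ by $O(\lambda^{-1/2})$. By the Mecke formula, the correlation functions of $P'$ of any fixed order are those of $P$ multiplied by $1+o(1)$. The term $|\nabla\varphi/\varphi|^2$ in $\sum_{i\in B}|A_i|^2$ therefore contributes $\int_B|\nabla\varphi|^2+o(1)$.

Next,
$$
\tfrac12\nabla_i\log\Gamma_B=-\lambda^{-1/2}e_i\sum_k\alpha_kX_k\nabla s_k(x_i).
$$
Under $P$, the sum $\sum_ie_i(\nabla s_k\cdot\nabla\varphi/\varphi)(x_i)$ is centred with bounded variance. The cross term is thus $O(\lambda^{-1/2})$. Also, $\lambda^{-1}\sum_i(\nabla s_k\cdot\nabla s_l)(x_i)$ converges to $\varrho|k|^2\delta_{kl}$ in $L^2(P)$. Hence
$$
\mathbb E'\,\frac12\sum_{i\in B}|A_i|^2=\frac12\int_B|\nabla\varphi|^2+\frac12\sum_k\frac{\varrho^2\alpha_k^2|k|^2}{1+2\varrho\alpha_k}+o(1). \tag{5.1}
$$

For the Coulomb energy, regard $\Gamma_B$ as a function of $X=(X_k)$, and write $s=(s_k)$. Taylor's formula gives
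$$
\frac14\sum_{e,e'=\pm1}ee'\,\Gamma_B\big(X+\lambda^{-1/2}(e\,s(x)+e's(y))\big)=\frac1\lambda\sum_{k,l}s_k(x)s_l(y)\,\partial_k\partial_l\Gamma_B(X)+O(\lambda^{-3/2}).
$$
In the Gaussian limit,
$$
\frac{\mathbb E_P\,\partial_k\partial_l\Gamma_B}{\mathbb E_P\Gamma_B}\longrightarrow-\frac{2\alpha_k\delta_{kl}}{1+2\varrho\alpha_k}.
$$
The Mecke formula therefore yields
$$
\mathbb E'\mathcal C_B=-\sum_k\frac{\varrho^2\alpha_k}{1+2\varrho\alpha_k}\iint\frac{s_k(x)s_k(y)}{|x-y|}\,dx\,dy+o(1). \tag{5.2}
$$

Since $\|s_k\|_2=1$ and $\|\nabla s_k\|_2=|k|$, the Cauchy–Schwarz inequality in Fourier space shows that the double integral is at least
$$
\frac{4\pi}{|k|^2}=|k|^2\alpha_k(1+\varrho\alpha_k).
$$
Adding (5.1) and (5.2), we see that mode $k$ contributes at most
$$
-\frac12\varrho^2\alpha_k^2|k|^2=-\frac{2\pi\varrho}{|k|^2}\Big(1-m\Big(\frac{4\pi\varrho}{|k|^4}\Big)\Big).
$$
This is the claim. ∎

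### 5.2. Adding the cores

In this subsection $R=1/\lambda$. Let $f_0$ be the scattering solution of $v_{a'}$, and put $f=\min\{1,f_0/(1-a'/R)\}$. Then $0\le f\le1$ and $f=1$ for $|x|\ge R$. Moreover [15, Appendix C],
$$
\int|\nabla f|^2+v_{a'}f^2=\frac{4\pi a'}{1-a'/R},\qquad\text{and hence}\qquad\|\nabla f\|_1^2\le CR^3a' . \tag{5.3}
$$
Set $J=\prod_{i<j}f(x_i-x_j)$. Let $P''$ be the probability measure proportional to $J^2P'$, with expectation $\mathbb E''$. This is the particle distribution of our trial state.

Write $J^2=\prod_B\omega_B$, where $\omega_B$ collects the pairs with midpoint in $B$. Then $0\le\omega_B\le1$, and $\omega_B$ depends only on the configuration in $B^*$. Furthermore,
$$
\mathbb E'(1-\omega_B)\le p:=C\lambda^2R^3=C/\lambda .
$$
For a family $S$ of cubes, put $\omega_S=\prod_{B\in S}\omega_B$. We claim that, for large $\lambda$,
$$
\mathbb E'[\omega_B\,\omega_S]\ge(1-2p)\,\mathbb E'\omega_S\qquad(B\notin S). \tag{5.4}
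$$

This is the induction of the Lovász local lemma [7]. Let $S'$ be obtained from $S$ by removing the at most $125$ cubes whose triples overlap $B^*$. By independence and induction on $|S|$,
$$
\mathbb E'[(1-\omega_B)\omega_S]\le p\,\mathbb E'\omega_{S'}\le p(1-2p)^{-125}\,\mathbb E'\omega_S\le2p\,\mathbb E'\omega_S .
$$
This proves (5.4).

Let $J_B^2$ be the product of the $\omega_{B'}$ over the cubes whose triples do not overlap $B^*$. Then $J\le J_B$. By (5.4) and independence, every $Y\ge0$ that depends only on the configuration in $B^*$ satisfies
$$
\frac{\mathbb E'[YJ_B^2]}{\mathbb E'J^2}\le(1+o(1))\,\mathbb E'Y . \tag{5.5}
$$

*Coulomb energy.* The measure $P''$ is invariant under reversing all charges in a single cube. As in [17], the interaction between different cubes therefore has mean zero.

By (5.5), the marginal of $P''$ on $B$ has density at most $1+o(1)$ with respect to $P'$. This density has mean $1$, so it tends to $1$ in $L^2(P')$. The charges are independent under $P$, which gives
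$$
\mathbb E'\mathcal C_B^2\le C\,\mathbb E_P\mathcal C_B^2\le C\iint_{B\times B}|x-y|^{-2}\,dx\,dy\le C .
$$
Consequently $\mathbb E''\mathcal C_B=\mathbb E'\mathcal C_B+o(1)$.

*Kinetic and core energies.* For $i\in B$, we have $|\nabla_iJ|\le J_B\sum_{j\ne i}|\nabla f(x_i-x_j)|$, and this vanishes if $d_i>R$. Hence
$$
|JA_i+\nabla_iJ|^2\le J_B^2\Big(|A_i|^2+\lambda\,\mathbf 1(d_i\le R)|A_i|^2+(1+\lambda^{-1})\Big(\sum_{j\ne i}|\nabla f(x_i-x_j)|\Big)^2\Big).
$$
Similarly, $v_{a'}(x_i-x_j)J^2\le(v_{a'}f^2)(x_i-x_j)\,J_B^2$.

We sum over $i\in B$ and use (5.5) to remove $J_B$. The resulting expectations under $P'$ are as follows.

- The term with $\mathbf 1(d_i\le R)$ is at most $C\lambda\cdot\lambda R^3=o(1)$, by the Mecke formula.
- The off-diagonal terms of the last square are at most $C\lambda^3\|\nabla f\|_1^2=o(1)$, by (5.3).
- The diagonal terms and the core potential contribute to the energy
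$$
\frac12\lambda^2K^3\varrho_B^2\int\big(|\nabla f|^2+v_{a'}f^2\big)+o(1)=2\pi gK^3\varrho_B^2+o(1).
$$

We combine these estimates with Lemma 5.1 and sum over $B$. Since $I_K$ is continuous and $I_K(0)=0$, the Riemann sums converge. The energy of the normalised trial state is therefore at most
$$
\Omega\Big(\int\frac{\kappa_0}2|\nabla\psi|^2+2\pi g_0\psi^4-I_K(\psi^2)+o(1)\Big). \tag{5.6}
$$

### 5.3. Conclusion of the proof of Proposition 2.2

It remains to fix the particle number. By (5.4) and the bound $\mathbb E_P\Gamma_B\ge c$, the density of $P''$ with respect to $P$ is at most $e^{C\Omega}=e^{o(N)}$. Under $P$, the number of particles of each sign is a Poisson variable with mean $\|\psi\|_2^2N/2$, which is a fixed fraction below $N/2$.

On the $n$-particle sector, $\mathcal H\ge-Cn^3$. This follows by sharing the kinetic energy among the pairs and using the hydrogen bound. By the Poisson tail estimate, the sectors with more than $N/2$ particles of some sign contribute at least $-e^{-cN}$ to the energy.

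Every other sector can be completed to $N$ particles by adding distant particles of arbitrarily small energy. Its energy per unit norm is therefore at least $\lambda^{-2}E(N,a)$, which is nonpositive. Thus $\lambda^{-2}E(N,a)$ is bounded above by (5.6).

Finally, $I_K(\varrho)$ is a Riemann sum of a nonnegative function. By Fatou's lemma and (2.3),
$$
\liminf_{K\to\infty}I_K(\varrho)\ge\int_{\mathbb R^3}\frac{2\pi\varrho}{|k|^2}\Big(1-m\Big(\frac{4\pi\varrho}{|k|^4}\Big)\Big)\frac{dk}{(2\pi)^3}=I_0\varrho^{5/4}.
$$
We let $K\to\infty$, using Fatou's lemma once more in $x$, and then minimise over $\psi$. Since $\lambda^2\Omega=N\lambda$, this proves Proposition 2.2. ∎

## Appendix A. Proof of Lemma 2.3

For $x\ne y$,
$$
\int\chi_\beta(x)\chi_\beta(y)\,d\beta=\int_0^\infty(\chi*\chi)\Big(\frac{x-y}r\Big)\frac{dr}{r^2}=\frac1{|x-y|}\int_{\mathbb R^3}\frac{(\chi*\chi)(z)}{4\pi|z|^2}\,dz=\frac{\mu_1}{4\pi|x-y|}.
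$$
The last step uses that the Fourier transform of $|z|^{-2}$ is $2\pi^2/|p|$. Since $\mu_1=4\pi$, this gives the identity in (2.4).

We have $|\hat\xi(p)|=|\hat\chi(p)|/|p|$. For a vector field $Y\in L^2$, Plancherel's theorem in the variable $z$ therefore gives
$$
\int r^{-4}|\langle\xi_\beta,Y\rangle|^2\,d\beta\le\int\frac{dp}{(2\pi)^3}\,|\hat Y(p)|^2\int_0^\infty\frac{\hat\chi(rp)^2}{r^3|p|^2}\,dr=\mu_{-3}\|Y\|_2^2 .
$$
The inequality in (2.4) follows by duality.

Lastly, $\|\chi\|_2^2=\mu_2/(2\pi^2)$, so that
$$
\frac{I_\chi}{I_0}=\frac{\mu_2}{\mu_1}\Big(\frac{\mu_{-3}}{\mu_1}\Big)^{1/4}.
$$
The right side is unchanged when $U$ is dilated or multiplied by a constant. It is also continuous in $U\ne0$ for the Schwartz topology, because $\hat\chi=-|p|^2\hat U$.

Choose a radial Schwartz function $U$ whose Fourier transform is real and supported in a thin shell around $|p|=1$. The right side is then close to $1$. This remains true after cutting off $U$ smoothly at a large radius, dilating its support into the unit ball, and normalising. ∎
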